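\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:asym}}
\newtheorem*{thmC}{Theorem \ref{thm:class}}

\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Sh}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\db}{\bar\partial}
\newcommand{\dvol}{d\mathrm{Vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pdeg}{pardeg}

\title{Semistability at infinity and $G_2$-instantons\\ over asymptotically cylindrical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

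\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient algebraic condition for a parabolic bundle on the compactification of an asymptotically cylindrical K\"ahler manifold to carry a compatible Hermitian Yang-Mills metric. Nothing is assumed along the divisor at infinity, where the condition turns out to be semistability. We decide when the solution converges exponentially and when its curvature is bounded, and we show that every finite energy solution with bounded curvature arises in this way. On surfaces this classifies all finite energy instantons. On Calabi-Yau $3$-folds it produces $G_2$-instantons with polynomial decay, and others with unbounded curvature.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Kovalev's twisted connected sums \cite{Kov} are assembled from pieces $W\times S^1$, where $W=\bar W\setminus D$ is an asymptotically cylindrical Calabi-Yau $3$-fold. Hermitian Yang-Mills (HYM) connections over $W$ pull back to $G_2$-instantons on such a piece. S\'a Earp \cite{SaE} constructed them on holomorphic bundles $\E\to\bar W$ whose restriction $\E|_D$ is \emph{stable}. Jacob and Walpuski \cite{JW} completed the proof of exponential decay, and extended the theorem to all asymptotically cylindrical K\"ahler manifolds and to reflexive sheaves, again asymptotic to a stable bundle.

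Mochizuki \cite{Moc2} proved a general existence theorem. Its input is a metric which already solves the equation up to an integrable error, and a stability condition expressed through that metric. J.~Zhang \cite{Zha} obtained an algebraic criterion, stability with respect to a pair of classes, under the assumption that $\E|_D$ is \emph{polystable}. He treats divisors with ample normal bundle, and curves in surfaces with normal bundle of degree zero. The algebraic results just mentioned all start from a HYM metric on $\E|_D$, and no such metric exists when $\E|_D$ is semistable but not polystable.

In the opposite direction, one wants to recover a holomorphic bundle over $\bar W$ from an instanton over $W$. In real dimension four this was studied by Guo \cite{Guo}, by Owens \cite{Owe}, who proved a conjecture of Donaldson for rank two and odd degree over $\Sigma\times S^1\times\mathbb R$, and by Charbonneau and Hurtubise \cite{CH}, for generic limits over $T^3\times\mathbb R$. In these settings the instantons converge exponentially.

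This article removes the hypothesis at infinity. In every rank and dimension, and allowing arbitrary holonomy around $D$, we address three questions:
\begin{description}
\item[(1)] which bundles over $\bar W$ carry a compatible HYM metric over $W$;
\item[(2)] how that metric behaves along the end;
\item[(3)] which HYM connections over $W$ are obtained.
\end{description}
The first is answered completely. For the second we characterise exponential convergence and boundedness of the curvature. The third is answered completely for surfaces. In higher dimensions our answer assumes bounded curvature, and the remaining case is left open (\emph{Subsection \ref{sub:future}}).

\section*{Summary}
\addcontentsline{toc}{section}{Summary}

\emph{Section \ref{sec:setting}} fixes the language. A parabolic bundle $\E_*$ is a holomorphic bundle over $\bar W$ with a weighted filtration along $D$, whose graded pieces we call $\G_j$. The reader may think of a single weight $0$, so that the only graded piece is $\E|_D$. Stability (\emph{Definition \ref{def:stable}}) asks that the $\G_j$ be semistable of the same slope, and imposes the usual degree inequality on those subsheaves of $\E$ which have this slope along $D$. A metric is \emph{adapted} if its distance from a model metric $H_0$ is $o(s)$, where $s$ is the length along the end. Our main result is the following.

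\begin{thmA}
A parabolic bundle admits an adapted HYM metric if and only if it is polystable of degree zero. The Chern connection of such a metric is unique.
\end{thmA}

The degree can be normalised by shifting all the weights, so this also solves the projective HYM problem. \emph{Subsection \ref{sub:reflexive}} extends the theorem to reflexive sheaves which are locally free near $D$. The work lies in \emph{Section \ref{sec:end}}, where the equation is solved along the end and its solutions are described.

\begin{thmB}
An adapted HYM metric has finite energy and lies within distance $O(\log s)$ of $H_0$. It converges exponentially to a model metric if the $\G_j$ are polystable, and otherwise the logarithmic rate is attained. Its curvature is bounded if and only if the Jordan-H\"older filtrations of the $\G_j$ consist of subbundles.
\end{thmB}

When $\E|_D$ is stable these statements recover the theorem of \cite{SaE}, and that of \cite{JW} for compactified data. The new ingredient is a comparison metric along the end, singular in codimension two, whose mean curvature is $O(s^{-2})$ on average over each cross-section. Rescaling the quotients of a filtration is a classical device. Logarithmic rescalings govern the HYM flow on semistable bundles \cite{HKKP,Lam} and isolated singularities of HYM connections \cite{CS}. Here the scale also depends on the distance to the singularities of the filtration, so that its quotients need not be locally free.

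\emph{Section \ref{sec:decay}} proves a curvature decay estimate through an isoperimetric inequality for the Chern-Simons action. The method is that of \cite{Weh,Zil}, and the inequality plays the role of the \L ojasiewicz inequality in \cite{MMR}. We need no nondegeneracy and obtain the explicit exponent $3/2$. It is exactly what is required to apply Mochizuki's prolongation theorem \cite{Moc1}, and it leads to a classification.

\begin{thmC}
Gauge classes of HYM connections over $W$ with finite energy and bounded curvature correspond bijectively to polystable parabolic bundles of degree zero, with weights in $[0,1)$, whose graded pieces have Jordan-H\"older filtrations by subbundles. If $W$ is a surface, the conditions on the curvature bound and on the filtrations hold automatically.
\end{thmC}

\emph{Section \ref{sec:conclusion}} assembles the proofs and gives two examples over Kovalev's manifolds. The results quoted from the literature are stated in \emph{Appendix \ref{app}}.

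\section{Parabolic bundles and cylindrical ends}\label{sec:setting}

\subsection{Asymptotically cylindrical K\"ahler manifolds}

Let $(\bar W,\bar\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq2$. Let $D$ be a connected smooth divisor which is the zero fibre of a proper holomorphic submersion $z$ from a neighbourhood of $D$ to a disc. Trivialise this family smoothly and write $z=e^{-s-i\alpha}$. The end of $W=\bar W\setminus D$ becomes $\{s\geq0\}\times S^1\times D$, and we extend $s$ to a smooth function which is negative on the rest of $W$. We write $Y_R=\{s=R\}$ for the cross-sections, $D_z$ for the fibres and $\eta=ds\wedge d\alpha$.

\begin{definition}
A K\"ahler form $\omega$ on $W$ is \emph{asymptotically cylindrical} if there are a K\"ahler form $\omega_D$ on $D$ and $\delta>0$ such that $\omega=\omega_D+\eta+O(e^{-\delta s})$, with all derivatives, in the product metric.
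\end{definition}

Fix such a form. The complex structure also differs from the product one by $O(e^{-s})$. The Calabi-Yau metrics of \cite{Kov} are examples; see also \cite[Theorem D]{HHN}. We assume $\delta\leq1$ and decrease $\delta$ when convenient. The positive constants $C,c$ may change from line to line.

Put $V=\mathrm{Vol}(D)$ and $\Delta=i\Lambda\db\partial=\frac12d^*d$. Since $s$ is pluriharmonic along the end, there
\begin{equation}\label{eq:s}
\Delta f(s)=-\tfrac12f''(s)|\nabla s|^2,\qquad
|\nabla s|^2\dvol=ds\wedge d\mu,\qquad d\mu:=d\alpha\wedge\frac{\omega^{n-1}}{(n-1)!}.
\end{equation}
Moreover $|\nabla s|=1+O(e^{-\delta s})$ and $\mu(Y_s)=2\pi V$. Choose a non-increasing smooth function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $\chi_R=\chi(s/R)$ and $\phi_R=\chi_R-\chi_{R_0}$, where $R_0$ is large and fixed.

A Hermitian metric $H$ on a holomorphic bundle is \emph{HYM} with constant $\lambda$ if
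$$K_H:=i\Lambda F_H-\lambda=0.$$
If $W$ is a Calabi-Yau $3$-fold and $\lambda=0$, its Chern connection pulls back to a $G_2$-instanton on $W\times S^1$ \cite{SaE}. Let $\nu=\nabla s/|\nabla s|$ and $N=F(\nu,J\nu)$. If $\Lambda_z$ is the contraction on $D_z$, the HYM equation reads
\begin{equation}\label{eq:slice}
i\Lambda_zF-\lambda=-iN.
\end{equation}
A connection has \emph{finite energy} if $\iota_\nu F\in L^2$ along the end. For a HYM connection with $n=2$ and $\lambda=0$, this just means $F\in L^2$.

\subsection{Stability and adapted metrics}

A \emph{parabolic bundle} $\E_*$ is a holomorphic bundle $\E\to\bar W$ of rank $r$, with a filtration by subbundles and real weights
$$\E|_D=\E^1\supsetneq\dots\supsetneq\E^{m+1}=0,\qquad a_1<\dots<a_m<a_1+1 .$$
Put $\G_j=\E^j/\E^{j+1}$ and $\G=\bigoplus\G_j$, and let $a$ act on $\G_j$ as $a_j$.

For a torsion-free sheaf $\mathcal F$ on $\bar W$, choose a smooth metric $h$ on $\det\mathcal F$ and set
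$$\lambda(\mathcal F)=\frac1{V\rk\mathcal F}\int_Di\Lambda_DF_h,\qquad
\deg\mathcal F=\lim_{R\to\infty}\int_{s\leq R}\big(i\Lambda F_h-\lambda(\mathcal F)\rk\mathcal F\big).$$
The first formula also applies to sheaves on $D$, where it gives a fixed positive multiple of the slope. The limit exists because the integrand has exponentially small integral over $Y_s$. By Stokes' theorem both numbers depend only on the rank and on $c_1(\mathcal F)$.

Suppose that $\omega$ is cohomologous to $\bar\omega$ on $W$, as in Kovalev's case. Then $\omega-\bar\omega$ has a primitive equal to $(s+\mathrm{const})d\alpha$ plus a form on $D$, up to $O(e^{-\delta s})$. Stokes' theorem now gives
\begin{equation}\label{eq:topdeg}
\deg\mathcal F=\tfrac{2\pi}{(n-1)!}\,c_1(\mathcal F)\cdot[\bar\omega]^{n-1}\qquad\text{whenever }\lambda(\mathcal F)=0.
\end{equation}

For a saturated subsheaf $\Sh\subset\E$, let $r_j$ be the generic rank of the $j$-th graded piece of the filtration induced on $\Sh|_D$, and put
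$$w(\Sh)=\sum_j a_jr_j,\qquad\pdeg\Sh=\deg\Sh+2\pi Vw(\Sh).$$
When dealing with $\E_*$ we always take $\lambda=\lambda(\E)$.

\begin{definition}\label{def:stable}
The parabolic bundle $\E_*$ is \emph{semistable at infinity} if each $\G_j$ is slope-semistable with $\lambda(\G_j)=\lambda$. It is \emph{stable of degree zero} if, in addition, $\pdeg\E=0$ and
$$\pdeg\Sh<0\quad\text{for all saturated $\Sh\subset\E$ with $0<\rk\Sh<r$ and $\lambda(\Sh)=\lambda$.}$$
It is \emph{polystable of degree zero} if it is a direct sum of such parabolic bundles with the same $\lambda$.
\end{definition}

This is the parabolic, cylindrical form of the stability for a pair of classes in \cite{Zha}. If $\E|_D$ is stable, there are no subsheaves to test.

Split the filtration smoothly, and identify $\E$ near $D$ with the pull-back of $\G$. Given a metric $h=\bigoplus h_j$ on $\G$, a \emph{model metric} is a metric $H_0$ equal to $\bigoplus e^{-2a_js}h_j$ along the end. In the \emph{cylindrical gauge}, obtained by applying $e^{-as}$, we have
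\begin{equation}\label{eq:gauge}
H_0=h,\qquad\db=\nabla_\infty^{0,1}+O(e^{-\delta s}),\qquad\nabla_\infty:=\nabla_h-ia\,d\alpha,
\end{equation}
with all derivatives. Indeed, the block $\G_j\to\G_k$ of the error is $O(e^{-(a_k-a_j)s})$ if $k>j$. If $k\leq j$ it vanished along $D$ before the change of gauge, so it is $O(e^{-(1+a_k-a_j)s})$. In particular $F_{H_0}=F_h+O(e^{-\delta s})$.

If $e_1,\dots,e_r$ is a local holomorphic frame near a point of $D$, compatible with the filtration and with weights $a(i)$, then $H_0$ and $H_0^{-1}$ are bounded, with all derivatives, in the frame $z^{-a(i)}e_i$.

For metrics $H$ and $H'=He^\xi$, put $d(H,H')=|\xi|=(\tr\xi^2)^{1/2}$. At each point this is the Riemannian distance on the space of inner products.

\begin{definition}
A metric $H$ on $\E|_W$ is \emph{adapted} if $\sup_{Y_s}d(H,H_0)=o(s)$. An \emph{end solution} is an adapted HYM metric defined for all large $s$.
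\end{definition}

The choice of $H_0$ does not matter. We shall use the following \emph{extension principle}. Suppose that the weights of two parabolic bundles lie in one half-open interval of length $1$. Then a holomorphic map between them over $W$, of norm at most $e^{o(s)}$, extends to a morphism of parabolic bundles. Indeed, its entry from weight $a_j$ to weight $a'_k$ is $O(|z|^{a_j-a_k'-\varepsilon})$ for all $\varepsilon>0$. So this entry is holomorphic across $D$, and it vanishes there if $a_j>a_k'$.

\subsection{Comparison of metrics}

Let $H'=He^\xi$ and $H_t=He^{t\xi}$, and put $\DD=\int_0^1|\db\xi|^2_{H_t}dt$. We have the standard identities \cite{Sim}
\begin{equation}\label{eq:var}
\tfrac d{dt}F_{H_t}=\db\partial_{H_t}\xi,\qquad
\tr(\xi\,\db\partial_{H_t}\xi)=\tfrac12\db\partial|\xi|^2-\tr(\db\xi\wedge\partial_{H_t}\xi).
\end{equation}
Contracting and integrating in $t$,
\begin{equation}\label{eq:cacc}
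\tfrac12\Delta|\xi|^2+\DD=\tr\big(\xi(K_{H'}-K_H)\big).
\end{equation}
Applying this to $(|\xi|^2+\varepsilon)^{1/2}$ gives, weakly,
\begin{equation}\label{eq:sub}
\Delta\,d(H,H')\leq|K_H|_H+|K_{H'}|_{H'}.
\end{equation}
Diagonalising $\xi$ and using $\int_0^1e^{tx}dt\geq(1+|x|)^{-1}$, we also get
\begin{equation}\label{eq:Dlower}
|\db\xi|_H^2\leq(1+2|\xi|)\,\DD .
\end{equation}
Put $q_H=|F_H|^2-|\Lambda F_H|^2$, so that $q_H\dvol=\tr F_H^2\wedge\omega^{n-2}/(n-2)!$.

\begin{lemma}\label{lem:BC}
For a compactly supported smooth function $\phi$,
$$\Big|\int\phi\,(q_{H'}-q_H)\Big|\leq C\int|\db\partial\phi|\,\DD+C\min\Big\{\int|\db\partial\phi||\xi||F_H|,\ \int|d\phi||\db\xi|_H|F_H|\Big\}.$$
\end{lemma}

\begin{proof}
Since $\frac d{dt}\tr F_{H_t}^2=2\db\partial\tr(\xi F_{H_t})$, the integral is a constant multiple of
$$\int_0^1\!\!\int\db\partial\phi\wedge\tr(\xi F_{H_t})\wedge\omega^{n-2}\,dt.$$
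By \eqref{eq:var}, $\tr(\xi F_{H_t})$ is the sum of $\tr(\xi F_H)$, an exact form and a form bounded by $C\DD$. The exact form contributes nothing. The first term is estimated directly, or after one integration by parts.
\end{proof}

A saturated subsheaf $\Sh$ of rank $k$ has a Pl\"ucker section $\sigma$ of $\Lambda^k\E\otimes(\det\Sh)^{-1}$, which vanishes in codimension at least two. Let $\pi$ be the orthogonal projection onto $\Sh$, and $h_\Sh$ a smooth metric on $\det\Sh$. The Chern-Weil formula \cite[\S3]{Sim} states that, as distributions,
\begin{equation}\label{eq:CW}
i\Lambda F_{h_\Sh}+\Delta\log|\sigma|^2=\tr(\pi\,i\Lambda F_H)-|\db\pi|^2 .
\end{equation}

\begin{lemma}[Maximum principle]\label{lem:max}
If $u\leq o(s)$ and $\Delta u\leq Be^{-\delta s}$ for $s\geq R$, then
$$\sup_{s\geq R}u\leq\sup_{Y_R}u+CBe^{-\delta R}.$$
In particular, a subharmonic function $u\leq o(s)$ on $W$ is constant.
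\end{lemma}

\begin{proof}
By \eqref{eq:s}, the function $u+CBe^{-\delta s}-\varepsilon s$ is subharmonic, and it tends to $-\infty$. Apply the usual maximum principle and let $\varepsilon\to0$.
\end{proof}

We shall also use the mean value inequality on unit cylinders, whose constant is uniform along the end.

\section{Hermitian Yang-Mills problem along the end}\label{sec:end}

\subsection{A singular comparison metric}\label{sub:comparison}

Assume that $\E_*$ is semistable at infinity. Concatenating Jordan-H\"older filtrations of the $\G_j$, we obtain saturated subsheaves
\begin{equation}\label{eq:JH}
0=\Sh_0\subset\dots\subset\Sh_p=\G
\end{equation}
whose quotients $\Q_l=\Sh_l/\Sh_{l-1}$ are torsion-free and stable, with $\lambda(\Q_l)=\lambda$. They are locally free outside an analytic set $Z\subset D$ of codimension at least two, which we take as small as possible.

Let $\rho\leq1$ be a regularised distance to $Z$, so that $|\nabla^k\rho|\leq C\rho^{1-k}$; put $\rho=1$ if $Z=\emptyset$. Then
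\begin{equation}\label{eq:vol}
\mathrm{Vol}\{\rho<\varepsilon\}\leq C\varepsilon^4,
\end{equation}
so $\rho^{-3}$ is integrable. Call a tensor on $D\setminus Z$ \emph{moderate} if it and each of its derivatives is bounded by a power of $1/\rho$.

Over $D\setminus Z$, the metric $h$ splits $\G$ as $\bigoplus\Q_l$, compatibly with the weights. In this splitting $\db_\G=\bigoplus\db_{\Q_l}+\beta$, where $\beta$ maps $\Q_k$ into the sum of the $\Q_l$ with $l<k$. Let $k_l$ be the admissible HYM metric on $\Q_l^{**}$ (\emph{Theorem \ref{thm:BS}}).

\begin{lemma}
The splitting, the form $\beta$, and the metrics $k_l$ and their inverses are moderate.
\end{lemma}

\begin{proof}
Cover $D$ by finitely many polydiscs, on slightly larger ones of which the $\Sh_l$ have finite sets of generators. Consider the $r$-tuples consisting of $\rk\Q_l$ generators of $\Sh_l$ for each $l$. Their determinants have no common zero outside $Z$. By \L ojasiewicz's inequality there is an exponent $b$ such that, for each $x\notin Z$, one of these determinants is at least $c\rho(x)^b$ in modulus on the ball of radius $c\rho(x)^b$ about $x$. Applying Gram-Schmidt to this frame shows that the splitting and $\beta$ are moderate.

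In the induced frames of the $\Q_l$, the matrices of the $k_l$ are bounded, by \emph{Theorem \ref{thm:BS}}. By the same theorem, $\det k_l$ is a smooth metric on the line bundle $\det\Q_l$. Since $\bigotimes\det\Q_l=\det\G$, the product of the determinants of these matrices is at least $c\rho^{2b}$. So their inverses are $O(\rho^{-2b})$. \emph{Lemma \ref{lem:interior}} then bounds the derivatives.
\end{proof}

For a large exponent $b$, define in the cylindrical gauge, for $s\geq3$ and $\rho>0$,
$$H_1=\bigoplus_l t^{-2l}k_l,\qquad t=(\rho^{-2}+s^4)^{-b/2}.$$

\begin{proposition}\label{prop:H1}
If $b$ is large enough, there is $b'$ such that
$$d(H_1,H_0)\leq C\log(s/\rho),\qquad|K_{H_1}|\leq Cs^{-2}\rho^{-3}+Ce^{-\delta s}(s/\rho)^{b'}.$$
If $Z=\emptyset$, the curvature of $H_1$ is bounded.
\end{proposition}

\begin{proof}
The metric $H_1$, its inverse and their first two derivatives are bounded by powers of $s/\rho$. This gives the first estimate. By \eqref{eq:gauge}, it also allows us to compute the curvature with the product K\"ahler structure and the operator $\nabla_\infty^{0,1}$, at the cost of an error $Ce^{-\delta s}(s/\rho)^{b'}$.

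The term $-ia\,d\alpha$ is closed and commutes with the other data, so it does not affect the curvature. The Chern connection is otherwise the diagonal one plus $\beta-\beta^*$. The diagonal connection has mean curvature $-2l\Delta\log t$ on $\Q_l$. Direct differentiation gives $|\nabla\log t|\leq C/\rho$ and
$$|\partial_s^2\log t|\leq Cs^{-2},\qquad|\nabla_D^2\log t|\leq\frac{C}{\rho^2(1+s^4\rho^2)}\leq Cs^{-2}\rho^{-3}.$$
The rescaling multiplies the norm of the block $\Q_k\to\Q_l$ of $\beta$ by $t^{k-l}\leq t$. So the terms involving $\beta$ are at most $Ct\rho^{-b_0}$, where $b_0$ is independent of $b$. As $t\leq s^{-2}\rho^{b-1}$, it suffices to take $b\geq b_0+1$. If $Z=\emptyset$, all the terms of the curvature are visibly bounded.
\end{proof}

\subsection{The exterior Dirichlet problem}

\begin{proposition}\label{prop:exterior}
If $\E_*$ is semistable at infinity, there is an end solution with $d(H,H_0)=O(\log s)$.
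\end{proposition}

\begin{proof}
Fix $\gamma>0$ with $\gamma b'<\delta$. Let $\zeta=1-\chi(e^{\gamma s}\rho)$, which vanishes where $\rho\leq e^{-\gamma s}$. By \emph{Proposition \ref{prop:H1}} and \eqref{eq:vol},
\begin{equation}\label{eq:zeta}
\int_{Y_s}\zeta|K_{H_1}|\leq Cs^{-2},\qquad\int_{Y_s}\big(1-\zeta+|\nabla\zeta|+|\Delta\zeta|\big)\leq Ce^{-2\gamma s}.
\end{equation}

Let $3\leq s_0<S$. By \emph{Theorem \ref{thm:Dir}} there is a HYM metric $H$ on $X=\{s_0\leq s\leq S\}$ equal to $H_0$ on the boundary. In what follows $C$ is independent of $s_0$ and $S$. Put
$$u=d(H,H_0),\qquad v=d(H,H_1),\qquad M=\max_X\frac u{\log s},\qquad I(s)=\int_{Y_s}\zeta v\,d\mu .$$
Note that $|u-v|\leq C\log(s/\rho)$, and that $\Delta v\leq|K_{H_1}|$ by \eqref{eq:sub}.

Fix $R\in(s_0,S)$. Let $\Gamma(s)$ be the piecewise linear function which vanishes at $s_0$ and $S$ and whose second derivative is minus the Dirac mass at $R$. Then $0\leq\Gamma\leq\min(s,R)$ and $|\Gamma'|\leq1$. Apply Green's formula to $\Gamma\zeta$ and $(v^2+\varepsilon)^{1/2}$, use \eqref{eq:s}, and let $\varepsilon\to0$:
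$$I(R)\leq\frac{S-R}{S-s_0}I(s_0)+\frac{R-s_0}{S-s_0}I(S)+2\int_X\Gamma\zeta|K_{H_1}|+2\int_Xv\big(\langle\nabla\Gamma,\nabla\zeta\rangle-\Gamma\Delta\zeta\big).$$
Since $u=0$ on the boundary, the first two terms are at most $C\log s_0+C\frac RS\log S\leq C\log R$. By \eqref{eq:zeta}, the third is at most
$$C\int_3^\infty\min(s,R)\,s^{-2}ds\leq C\log R.$$
On the support of $\zeta$ we have $v\leq M\log s+Cs$. So the fourth term is at most
$$C(M+1)\int_{s_0}^\infty s^2e^{-2\gamma s}ds\leq C(M+1)e^{-\gamma s_0}.$$
The part of $Y_R$ where $\zeta<1$ is controlled by \eqref{eq:zeta} and the definition of $M$. Altogether,
$$\int_{Y_R}u\,d\mu\leq C(1+Me^{-\gamma s_0})\log R .$$

Extended by zero, $u$ satisfies $\Delta u\leq\sup|K_{H_0}|$ weakly along the whole end. The mean value inequality therefore gives $M\leq C(1+Me^{-\gamma s_0})$. Fix $s_0$ so large that the last term can be absorbed. Then $M$ is bounded independently of $S$. By \emph{Lemma \ref{lem:interior}}, a subsequence of the solutions converges smoothly on compact subsets of $\{s>s_0\}$ as $S\to\infty$.
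\end{proof}

\subsection{Semistability and energy of end solutions}

In this \emph{Subsection} nothing is assumed about $\E_*$.

\begin{proposition}\label{prop:nec}
If there is an end solution $H$, then $\E_*$ is semistable at infinity.
\end{proposition}

\begin{proof}
The number $\lambda$ is a weighted average of the $\lambda(\G_j)$. So it suffices to exclude a saturated subsheaf $\Sh\subset\G_j$, of rank $k$ say, with $\lambda(\Sh)>\lambda$.

Give $L=(\det\Sh)^{-1}$ a HYM connection over $D$, pull it back to the end, and add $ika_j\,d\alpha$ to it. In the cylindrical gauge, the Pl\"ucker section $\sigma$ of $\Sh$ becomes a section of $\Lambda^k\E\otimes L$ with $\db\sigma=O(e^{-\delta s})$, by \eqref{eq:gauge}. Now use the metric $H$ on $\E$. As $H$ is adapted, $|\sigma|\leq e^{o(s)}$, $\int_{Y_s}|\sigma|^2\geq e^{-o(s)}$ and $|\db\sigma|\leq Ce^{-3\delta s/4}$.

On $\Lambda^k\E\otimes L$ we have $i\Lambda F\leq-c$ for large $s$. The identity $\partial^*\partial-\db^*\db=i\Lambda F$ holds for any unitary connection. It gives $c\|v\|^2\leq\|\db v\|^2$ for exponentially decaying sections $v$ supported far along the end. Take
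$$v=(1-\chi_{R_0})\,e^{-\varepsilon|s-R|}\sigma,\qquad0<\varepsilon<\delta/2.$$
Then $\|\db v\|^2\leq C\varepsilon^2\|v\|^2+C_\varepsilon e^{-2\varepsilon R}$. For small fixed $\varepsilon$ we conclude that $\|v\|^2\leq C_\varepsilon e^{-2\varepsilon R}$. But $\|v\|^2\geq e^{-o(R)}$, a contradiction for large $R$.
\end{proof}

\begin{proposition}\label{prop:energy}
Every end solution $H$ has finite energy.
\end{proposition}

\begin{proof}
Write $H=H_0e^\xi$. Test \eqref{eq:cacc} against $\chi_{2R}-\chi_{R/2}$. As $K_{H_0}$ is bounded and $|\xi|=o(s)$, this gives $\int_{R\leq s\leq2R}\DD=o(R^2)$. On the same region $|\db\partial\phi_R|\leq CR^{-2}$, so \emph{Lemma \ref{lem:BC}} yields
\begin{equation}\label{eq:q}
\int\phi_R\,(q_H-q_{H_0})=O(1).
\end{equation}
In particular $\int\phi_R|F_H|^2=O(R)$, so $e^{-\delta s}|F_H|^2$ is integrable. Hence \eqref{eq:q} remains true for the measure $|\nabla s|^2\dvol=\eta\wedge\dvol_{D_z}$.

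Let $F_z$ be the restriction of the curvature to $D_z$. The integral $q_0=\int_{D_z}(|F_z|^2-|\Lambda_zF_z|^2)$ is a characteristic number, independent of $z$ and of the metric. Similarly $\int_{D_z}\tr N=0$, by \eqref{eq:slice}. Since $F_H$ has type $(1,1)$, we have $|F_H|^2=|F_z|^2+2|\iota_\nu F_H|^2-|N|^2$. Using \eqref{eq:slice} again, and \eqref{eq:gauge} for $H_0$,
$$\int_{D_z}q_H=q_0+2\int_{D_z}|\iota_\nu F_H|^2,\qquad\int_{D_z}q_{H_0}=q_0+O(e^{-\delta s}).$$
Substitute in \eqref{eq:q} and let $R\to\infty$.
\end{proof}

\subsection{Asymptotic behaviour of the solutions}

\begin{theorem}\label{thm:asym}
Let $H$ be an end solution for $\E_*$. Then $\E_*$ is semistable at infinity, $H$ has finite energy, and $d(H,H_0)=O(\log s)$. Moreover:
\begin{enumerate}[(1)]
\item If all the $\G_j$ are polystable, then $H$ converges exponentially, with all derivatives in the cylindrical gauge, to a model metric built from HYM metrics on the $\G_j$.
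\item Otherwise, for some $b>0$ and all large $s$,
$$\sup_{Y_s}|N|\geq cs^{-b},\qquad\text{and}\qquad\limsup_{s\to\infty}\frac{\sup_{Y_s}d(H,H_0)}{\log s}\geq\frac14 .$$
\item The curvature $F_H$ is bounded if and only if the filtration \eqref{eq:JH} consists of subbundles.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two assertions are \emph{Propositions \ref{prop:nec}} and \emph{\ref{prop:energy}}. By \eqref{eq:sub} and \emph{Lemma \ref{lem:max}}, $H$ is at bounded distance from the solution of \emph{Proposition \ref{prop:exterior}}. This gives the logarithmic bound.

By \emph{Lemma \ref{lem:interior}}, the metric $H$, its inverse and their derivatives now grow at most polynomially in the cylindrical gauge. Regard $h_z=H|_{D_z}$ as a metric on the fixed holomorphic bundle $\G\to D$. Then \eqref{eq:gauge} and \eqref{eq:slice} give
\begin{equation}\label{eq:transfer}
F_{h_z}=F_H|_{D_z}+O(e^{-\delta s/2}),\qquad K_{h_z}=-iN+O(e^{-\delta s/2}).
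\end{equation}

\emph{Proof of (1).} We use hole-filling, as in \cite{HHN,JW}. Choose the $h_j$ to be HYM, so that $K_{H_0}=O(e^{-\delta s})$, and write $H=H_0f$. By \emph{Lemmas \ref{lem:max}} and \emph{\ref{lem:interior}}, $f$ and $f^{-1}$ are bounded with all derivatives. Testing \eqref{eq:cacc} against $\phi_R$ and using \eqref{eq:Dlower} shows that $J(R)=\int_{s\geq R}|\nabla_\infty f|^2$ is finite.

Let $f_R$ be the $L^2$ projection of $f$, over $\{R\leq s\leq R+3\}$, onto the $\nabla_\infty$-parallel endomorphisms. By Poincar\'e's inequality, over this cylinder,
$$\|f-f_R\|_{L^2}^2\leq C\big(J(R)-J(R+3)\big).$$
The endomorphism $f_R$ is self-adjoint with constant eigenvalues, so it is uniformly positive for large $R$. No two weights differ by an integer, so $f_R$ is pulled back from parallel endomorphisms of the $\G_j$. Thus $H_R=H_0f_R$ is again a model metric built from HYM metrics, and $K_{H_R}=O(e^{-\delta s})$ uniformly in $R$.

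Put $\theta_R=\sup_{s\geq R+1}d(H,H_R)$. The mean value inequality on $Y_{R+1}$ and \emph{Lemma \ref{lem:max}} give
$$\theta_R^2\leq C\big(J(R)-J(R+3)\big)+Ce^{-\delta R}.$$
Now test \eqref{eq:cacc}, for the pair $(H_R,H)$, against $\chi_{R'}$ times a function which rises from $0$ to $1$ on $[R+1,R+2]$. Letting $R'\to\infty$ gives
$$J(R+3)\leq C\theta_R^2+Ce^{-\delta R}.$$
Together these inequalities show that $J(R)$ and $\theta_R$ decay exponentially. So the $f_R$ converge, and $f$ tends exponentially to their limit. The derivatives follow by interpolation.

\emph{Proof of (2).} The bundle $\G$ is semistable and not polystable. So it has a saturated subsheaf $\Sh$ with $\lambda(\Sh)=\lambda$ which is not a direct summand. The $L^2$ endomorphisms of $\G$ which take values in $\Sh$ and are the identity on $\Sh$ form a closed affine space. It is disjoint from the finite-dimensional space $H^0(\mathrm{End}\,\G)$, hence at positive distance from it. By the spectral gap of $\db^*\db$, the $h_z$-orthogonal projection $\pi$ onto $\Sh$ satisfies $\|\db\pi\|_{L^2(h)}\geq c$, with $c$ independent of $z$.

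Let $\kappa(s)=\exp\sup_{Y_s}d(H,H_0)$. By \eqref{eq:CW} and \eqref{eq:transfer},
$$c\kappa^{-2}\leq\|\db\pi\|^2_{L^2(h_z)}=\int_D\tr(\pi K_{h_z})\leq C\|N\|_{L^2(D_z)}+Ce^{-\delta s/2}.$$
Since $\kappa$ grows at most polynomially, we get the lower bound on $N$. Finite energy gives $\int\kappa^{-4}ds<\infty$, so $\kappa\geq s^{1/4}$ for some arbitrarily large values of $s$.

\emph{Proof of (3).} Suppose that $F_H$ is bounded. Choose $z_i\to0$ with $\|N\|_{L^2(D_{z_i})}\to0$. Give $\det\Sh_l$ a HYM metric, and rescale the Pl\"ucker section of $\Sh_l$ to a section $\sigma_i$ of unit $L^2$ norm for $h_{z_i}$. By \eqref{eq:transfer} the curvatures of the $h_{z_i}$ are uniformly bounded. So $|\sigma_i|$ and $|\nabla\sigma_i|$ are uniformly bounded, by elliptic regularity in local Coulomb gauges. Bochner's formula gives
$$\|\nabla\sigma_i\|^2_{L^2}\leq C\|K_{h_{z_i}}\|_{L^2}\to0.$$
Hence $|\sigma_i|$ tends uniformly to a positive constant. The Pl\"ucker section has no zeros, so $\Sh_l$ is a subbundle.

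Conversely, suppose that $Z=\emptyset$ and write $H=H_1e^\xi$. Then $|\xi|=O(\log s)$, $K_{H_1}=O(s^{-2})$, and $F_{H_1}$ is bounded. Testing \eqref{eq:cacc} against $\chi_{2R}-\chi_{R/2}$ and using \eqref{eq:Dlower},
$$\int_{R\leq s\leq2R}\big(\DD+|\db\xi|^2_{H_1}\big)\leq CR^{-1}\log^3R .$$
Apply \emph{Lemma \ref{lem:BC}} to a bump function of a fixed small radius $\varrho$. It gives $\int_{B_\varrho}|F_H|^2\leq C\varrho^{2n}+o(1)$ as the ball moves to infinity, with $C$ independent of $\varrho$. For small $\varrho$, \emph{Theorem \ref{thm:eps}} bounds the curvature.
\end{proof}

\section{Curvature decay}\label{sec:decay}

We now start from a HYM connection $A$ over the end, with no given extension across $D$.

\begin{theorem}\label{thm:decay}
Suppose that $F_A$ is bounded, and that $\iota_\nu F_A$ is square integrable or tends uniformly to zero. Then
$$\int_{s\geq R}|\iota_\nu F_A|^2\leq CR^{-3},\qquad|\iota_\nu F_A|\leq Cs^{-3/2},\qquad|N|\leq Cs^{-2}.$$
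\end{theorem}

\subsection{Preliminary analysis}

A HYM connection is Yang-Mills, so all the covariant derivatives of $F=F_A$ are bounded. In product coordinates write
$$F=F_D+ds\wedge P+d\alpha\wedge Q+N\,ds\wedge d\alpha,\qquad\psi=\iota_{\partial_s}F=P+N\,d\alpha.$$
This $N$ and $\psi$ differ from the earlier $N$ and $\iota_\nu F$ by $O(e^{-\delta s})$. If $I$ is the complex structure of $D$, the HYM equations give
\begin{equation}\label{eq:comp}
Q\circ I=P+O(e^{-\delta s}),\qquad K_D:=i\Lambda_DF_D-\lambda=-iN+O(e^{-\delta s}).
\end{equation}

The Weitzenb\"ock formula expresses $(\nabla^*\nabla F)_{ij}$ as a multiple of $\sum_k[F_{ik},F_{kj}]$, plus terms linear in $F$ and in the Riemannian curvature. The fields $\partial_s,\partial_\alpha$ are parallel up to $O(e^{-\delta s})$. For $i=s$ each commutator contains a factor $\psi$, and for $(i,j)=(s,\alpha)$ only the commutators $[P_k,Q_k]$ survive. By Kato's inequality,
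\begin{equation}\label{eq:weitz}
\Delta|\psi|\leq C|\psi|+Ce^{-\delta s},\qquad\Delta|N|\leq C|\psi|^2+Ce^{-\delta s}.
\end{equation}
Put $\mathsf e(s)=\int_{Y_s}|\psi|^2$ and $\epsilon(s)=\sup_{Y_s}|\psi|+e^{-\delta s}$. The first inequality gives
\begin{equation}\label{eq:eps}
\epsilon(s)^2\leq C\int_{s-1}^{s+1}\mathsf e+Ce^{-2\delta s}.
\end{equation}
So $\epsilon(s)\to0$ under either hypothesis of the theorem.

For an orthogonal projection $\Pi$ of the bundle over a slice $D_z\simeq D$, let $F_\Pi$ be the curvature of the connection induced on its image. Put $\ell(\Pi)=\int_D(i\Lambda_D\tr F_\Pi-\lambda\rk\Pi)$, a topological number.

\begin{lemma}\label{lem:quant}
Fix $C_0$. If $s$ is large and $|\nabla_D\Pi|\leq C_0\sqrt{\epsilon(s)}$, then $\ell(\Pi)=0$ and
$$\Big|\int_D\tr(\Pi K_D)\Big|\leq C\sup|\nabla_D\Pi|^2.$$
\end{lemma}

\begin{proof}
By the Gauss equation, $\ell(\Pi)$ differs from $\int_D\tr(\Pi K_D)$ by at most $C\sup|\nabla_D\Pi|^2$. Hence $\ell(\Pi)=O(\epsilon)$. The first Chern class of the image of $\Pi$ is integral and has a uniformly bounded representative. So it lies in a fixed finite subset of $H^2(D,\mathbb R)$, and $\ell(\Pi)$ takes finitely many values. It therefore vanishes when $\epsilon$ is small.
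\end{proof}

\subsection{An isoperimetric inequality}

For any unitary connection put $\hat F=F+\frac{i\lambda}{n-1}\omega_D$. For two connections over $Y_s$, joined by the segment $A_t$, define
$$T(A_0,A_1)=2\int_{Y_s}\int_0^1\tr\big((A_1-A_0)\wedge\hat F_{A_t}\big)\,dt\wedge\omega_D^{n-2}.$$
This is the Chern-Simons transgression of $\tr\hat F^2\wedge\omega_D^{n-2}$. It is invariant under simultaneous gauge transformations, and $T(A_0,A_2)=T(A_0,A_1)+T(A_1,A_2)$.

Let $g$ be the holonomy of $A$ around the $\alpha$-circles. It is parallel along those circles, and $|\nabla_Dg|\leq2\pi\sup_{Y_s}|Q|\leq C\epsilon$. So its eigenvalues oscillate by $O(\epsilon)$ over $Y_s$. For large $s$ we can therefore write $g=e^{-2\pi\Phi}$, where the eigenvalues of $i\Phi$ lie in an interval $(c_0-1,c_0)$, with $0\leq c_0<1$, at distance at least $1/(4r)$ from its endpoints. We call such a $\Phi$ a \emph{branch}. It satisfies $\nabla_\alpha\Phi=0$ and $|\nabla_D\Phi|\leq C\epsilon$. Near any given large value of $s$, one $c_0$ serves for all nearby values.

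The connection $A'=A-\Phi\,d\alpha$ has trivial holonomy around the circles. Its parallel transport identifies the bundle over $Y_s$ with the pull-back of its restriction to $\{\alpha=0\}$. Let $A^0$ be the pull-back of $A|_{\{\alpha=0\}}$ under this identification, and define the \emph{action}
$$\A(s)=T(A^0,A).$$

\begin{lemma}\label{lem:action}
For large $s$, the action is independent of the branch, and
$$\A'(s)=2(n-2)!\,\mathsf e(s)+O(e^{-\delta s}).$$
\end{lemma}

\begin{proof}
Two branches differ by $\pm i\Pi$, where $\Pi$ is a spectral projection of $g$ with $|\nabla_D\Pi|\leq C\epsilon$. The two connections $A^0$ are then related by the gauge transformation $u=e^{\pm i\alpha\Pi_0}$, where $\Pi_0=\Pi|_{\{\alpha=0\}}$. By additivity and gauge invariance, $T(B,u^*B)$ is independent of the connection $B$. Take $B$ to be pulled back from $D$ and to preserve $\Pi_0$. Then $u^*B-B=\pm i\Pi_0\,d\alpha$, so $T(B,u^*B)$ is a multiple of $\ell(\Pi_0)$. This vanishes by \emph{Lemma \ref{lem:quant}}.

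Over a short cylinder $[s,s']\times S^1\times D$, use a single branch and perform the same construction. The resulting $A^0$ is pulled back from $[s,s']\times D$, so $\tr\hat F_{A^0}^2\wedge\omega_D^{n-2}=0$ for dimension reasons. By Stokes' theorem, $\A(s')-\A(s)$ is the integral over the cylinder of
$$\tr\hat F_A^2\wedge\omega_D^{n-2}=2\,\eta\wedge\tr(N\hat F_D-P\wedge Q)\wedge\omega_D^{n-2}.$$
By \eqref{eq:comp}, this form is $\big(2(n-2)!(|N|^2+|P|^2)+O(e^{-\delta s})\big)\dvol$.
\end{proof}

\begin{proposition}\label{prop:iso}
For large $s$ we have $|\A(s)|\leq C\epsilon(s)^{3/2}$.
\end{proposition}

\begin{proof}
In the identification above, $A'=A^0+B(\alpha)$, where $B(\alpha)$ is a $1$-form on $D$ with $B(0)=0$ and $\partial_\alpha B=Q+\nabla_D\Phi=O(\epsilon)$. Hence
$$T(A^0,A')=\int_{Y_s}\tr(B\wedge d\alpha\wedge\partial_\alpha B)\wedge\omega_D^{n-2}=O(\epsilon^2).$$
Since $A-A'=\Phi\,d\alpha$, the remaining term $T(A',A)$ is a constant multiple of $\int_{Y_s}\tr(i\Phi K_D)$.

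Let $t_1\leq\dots\leq t_r$ be the eigenvalues of $i\Phi$ at one point of $Y_s$, and let $\gamma_j=t_{j+1}-t_j$. A gap with $\gamma_j\geq\sqrt\epsilon$ persists over all of $Y_s$, because the eigenvalues oscillate by $O(\epsilon)$. The spectral projection $\Pi_j$ above such a gap is smooth, and $|\nabla_D\Pi_j|\leq C\epsilon/\gamma_j\leq C\sqrt\epsilon$. Moreover
$$i\Phi=t_1+\sum_{\gamma_j\geq\sqrt\epsilon}\gamma_j\Pi_j+O(\sqrt\epsilon).$$
Apply \emph{Lemma \ref{lem:quant}} on each slice, to the identity and to the $\Pi_j$, and recall that $K_D=O(\epsilon)$:
$$\Big|\int_{Y_s}\tr(i\Phi K_D)\Big|\leq C\sum_{\gamma_j\geq\sqrt\epsilon}\gamma_j\frac{\epsilon^2}{\gamma_j^2}+C\epsilon^{3/2}\leq C\epsilon^{3/2}.\qedhere$$
\end{proof}

\subsection{End of proof of \emph{Theorem \ref{thm:decay}}}

By \emph{Proposition \ref{prop:iso}}, $\A(s)\to0$. So \emph{Lemma \ref{lem:action}} shows that $\mathsf E(s)=\int_s^\infty\mathsf e$ is finite, and that
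$$\mathsf E(s)\leq C\epsilon(s)^{3/2}+Ce^{-\delta s}.$$
Put $x_k=\mathsf E(2k)+e^{-\delta k}$. Taking $s=2k+1$ and using \eqref{eq:eps}, we find
$$x_{k+1}^{4/3}\leq C(x_k-x_{k+1}).$$
If $x_k\leq2x_{k+1}$, it follows that $x_{k+1}^{-1/3}-x_k^{-1/3}\geq\frac13x_k^{-4/3}(x_k-x_{k+1})\geq c$. If $x_k>2x_{k+1}$, the same difference is at least $(1-2^{-1/3})x_{k+1}^{-1/3}\geq c$. Hence $x_k\leq Ck^{-3}$. This is the first estimate, and \eqref{eq:eps} gives the second.

For the third, let $y(s)=\int_{Y_s}|N|\,d\mu$. By \eqref{eq:s} and \eqref{eq:weitz}, $y''\geq-C\mathsf e-Ce^{-\delta s}$ weakly. Comparing $y(R)$ with its average over $[R/2,3R/2]$,
$$y(R)\leq\frac1R\int_{R/2}^{3R/2}y+CR\int_{R/2}^{3R/2}(\mathsf e+e^{-\delta s})\leq CR^{-1/2}\mathsf E(R/2)^{1/2}+CR^{-2}\leq CR^{-2}.$$
Finally $\Delta|N|\leq Cs^{-3}$, by \eqref{eq:weitz} and the second estimate. The mean value inequality gives $|N|\leq Cs^{-2}$.\qed

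\section{Conclusion}\label{sec:conclusion}

\subsection{Solution of the Hermitian Yang-Mills problem}

It remains to match algebraic stability with the analytic stability of \cite{Sim,Moc2}. In the next two lemmas, $H$ is a metric on $\E|_W$ which is an end solution for large $s$. We write $\pi$ for the $H$-orthogonal projection onto a saturated subsheaf $\Sh$ of rank $k$.

\begin{lemma}\label{lem:degree}
If $\Sh\subset\E$ is defined over $\bar W$, then as $R\to\infty$,
$$\int\chi_R\big(\tr(\pi K_H)-|\db\pi|^2\big)=k\big(\lambda(\Sh)-\lambda\big)\int\chi_R+\pdeg\Sh+o(1).$$
\end{lemma}

\begin{proof}
By \eqref{eq:CW} it suffices to show that $\int\log|\sigma|^2_H\,\Delta\chi_R\to2\pi Vw$, where $w=w(\Sh)$.

In a compatible frame near a point of $D$, $|\sigma|^2_{H_0}$ is comparable to $\sum_I|z|^{2a(I)}|\sigma_I|^2$, where $a(I)$ is the total weight of the multi-index $I$. At a general point of $D$, part of such a frame can be chosen to span $\Sh$, so there $|\sigma|_{H_0}$ is comparable to $|z|^w$. Thus the least value of $a(I)+\mathrm{ord}_D\,\sigma_I$ is $w$. Near every point of $D$ we then have
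$$c|f||z|^w\leq|\sigma|_{H_0}\leq C|z|^w,$$
for a holomorphic function $f$ which does not vanish identically on $D$. The integrals of $\log|f|$ over the slices stay bounded as $z\to0$. As $H$ is adapted,
$$\int_{Y_s}\log|\sigma|_H^2\,d\mu=-4\pi Vws+o(s).$$
Now use \eqref{eq:s}, together with $\int s\chi_R''ds=1$ and $\int s|\chi_R''|ds\leq C$.
\end{proof}

Let $\vartheta(s)$ be a smooth function which vanishes for $s\leq R_0$ and satisfies $0\leq\vartheta\leq1-e^{-\delta s/2}$ beyond that, with equality on the right for large $s$. If $R_0$ is large, then
\begin{equation}\label{eq:tilde}
\tilde\omega=\omega-\vartheta\,\eta
\end{equation}
is a K\"ahler form on $W$, comparable to $\omega_D+e^{-\delta s/2}\eta$ along the end. So it has finite volume, and $\tilde\omega\geq c\bar\omega$.

\begin{lemma}\label{lem:extend}
If $\Sh\subset\E|_W$ has $\db\pi\in L^2$, then $\Sh$ extends to a saturated subsheaf of $\E$ over $\bar W$.
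\end{lemma}

\begin{proof}
Let $\theta_H$ be the curvature current $iF$ of the metric induced by $H$ on $\det\Sh$. The slices are homologous, so for almost every $z$,
$$\int_{D_z}\theta_H\wedge\frac{\omega^{n-2}}{(n-2)!}=kV\lambda',$$
with $\lambda'$ independent of $z$. By \eqref{eq:CW} on $D_z$ and \eqref{eq:slice}, $\lambda'-\lambda\leq C\|N\|_{L^2(D_z)}$. Finite energy then forces $\lambda'\leq\lambda$. Since $\eta^2=0$,
$$\int\phi_R\,\theta_H\wedge\frac{\tilde\omega^{n-1}}{(n-1)!}=\int\phi_R\big(k\lambda-|\db\pi|^2\big)-kV\lambda'\int\phi_R\vartheta\,ds\,d\alpha\ \geq\ -C .$$

Let $\bar H$ be a smooth metric on $\E$ over $\bar W$, and let $\bar\pi$ be the corresponding projection. Then $\theta_H-\theta_{\bar H}=i\db\partial f$ with $f=O(s)$. Integrating by parts and using $\chi_R''=O(R^{-2})$, we see that the same lower bound holds for $\theta_{\bar H}$.

The curvature of $\bar H$ is bounded with respect to $\tilde\omega$, and $\tilde\omega$ has finite volume. So \eqref{eq:CW}, for $\tilde\omega$, shows that $\db\bar\pi$ is square integrable for $\tilde\omega$, hence for $\bar\omega$. As $\bar\pi$ is bounded and self-adjoint, and $D$ has real codimension two, $\bar\pi$ is of class $W^{1,2}$ across $D$. Apply \emph{Theorem \ref{thm:UY}}.
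\end{proof}

\begin{theorem}\label{thm:main}
Let $W=\bar W\setminus D$ be an asymptotically cylindrical K\"ahler manifold and let $\E_*$ be a parabolic bundle. Then
$$\boxed{\ \E_*\text{ has an adapted HYM metric}\iff\E_*\text{ is polystable of degree zero.}\ }$$
Any two such metrics have the same Chern connection, and differ by a parallel automorphism of $\E_*$. Their behaviour along the end is given by \emph{Theorem \ref{thm:asym}}.
\end{theorem}

\begin{proof}
\emph{Existence.} We may assume that $\E_*$ is stable. Extend the end solution of \emph{Proposition \ref{prop:exterior}} to a metric $H$ over $W$, so that $K_H$ has compact support. By \emph{Lemma \ref{lem:degree}}, $\int\tr K_H=\pdeg\E=0$. After a bounded conformal change (\emph{Theorem \ref{thm:poisson}}), we may assume that $\tr K_H=0$. Then $K_H$ still has compact support.

Let $\Sh\subset\E|_W$ be saturated, with $0<\rk\Sh<r$, and consider
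$$\int_W\big(\tr(\pi K_H)-|\db\pi|^2\big).$$
If $\db\pi\notin L^2$, this is $-\infty$. Otherwise $\Sh$ extends, by \emph{Lemma \ref{lem:extend}}. Since the integral is finite, \emph{Lemma \ref{lem:degree}} shows that $\lambda(\Sh)=\lambda$ and that the integral equals $\pdeg\Sh$. In both cases it is negative.

The manifold $W$ satisfies the hypotheses of \emph{Theorem \ref{thm:Moc}} with $\varphi=e^{-\delta s}$, by \emph{Lemma \ref{lem:max}} and the mean value inequality. Since $\Delta s^2=-1+O(e^{-\delta s})$, \emph{Theorem \ref{thm:poisson}} provides a function $f_0$ with $\Delta f_0=-\lambda$. Apply \emph{Theorem \ref{thm:Moc}} to $He^{f_0}$, and multiply the result by $e^{-f_0}$. We obtain a HYM metric at bounded distance from $H$, hence adapted.

\emph{Necessity.} Let $H$ be an adapted HYM metric. By \emph{Proposition \ref{prop:nec}}, $\E_*$ is semistable at infinity. By \emph{Lemma \ref{lem:degree}}, $\pdeg\E=0$, and $\pdeg\Sh=-\|\db\pi\|^2$ whenever $\lambda(\Sh)=\lambda$. If this vanishes for a proper nonzero $\Sh$, then $\pi$ is holomorphic and self-adjoint, hence parallel. By the extension principle it splits $\E_*$ into two parabolic bundles with the same $\lambda$. Each carries an adapted HYM metric, and we conclude by induction on the rank.

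\emph{Uniqueness.} If $H$ and $He^\xi$ are two solutions, then $|\xi|$ is subharmonic and $o(s)$. It is constant by \emph{Lemma \ref{lem:max}}, so $\db\xi=0$ by \eqref{eq:cacc}. Thus $\xi$ is parallel, and the extension principle applies to $e^\xi$.
\end{proof}

\subsection{Classification of instantons}

\begin{theorem}\label{thm:class}
Fix $r$ and $\lambda$. \emph{Theorem \ref{thm:main}} induces a bijection between:
\begin{enumerate}[(a)]
\item isomorphism classes of polystable parabolic bundles of degree zero and rank $r$, with $\lambda(\E)=\lambda$ and weights in $[0,1)$, whose graded pieces have Jordan-H\"older filtrations by subbundles;
\item gauge classes of $U(r)$ HYM connections over $W$ with constant $\lambda$, finite energy and bounded curvature.
\end{enumerate}
The graded pieces are polystable exactly when $\iota_\nu F$ decays exponentially. If $n=2$, the conditions on the Jordan-H\"older filtrations and on the boundedness of the curvature may be omitted.
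\end{theorem}

\begin{proof}
The map from (a) to (b) is well defined by \emph{Theorems \ref{thm:main}} and \emph{\ref{thm:asym}}. A unitary isomorphism between two of the resulting connections is holomorphic and bounded, and so is its inverse. By the extension principle, the map is injective.

Let $A$ be as in (b). By \emph{Theorem \ref{thm:decay}}, $s^2|N|+s|\iota_\nu F|+|F|$ is bounded. In local holomorphic coordinates $(z,x)$ near $D$, this says that $F$ is bounded with respect to $s^{-2}(ds^2+d\alpha^2)+|dx|^2$. By \emph{Theorem \ref{thm:acc}}, the holomorphic bundle defined by $A$ extends to a parabolic bundle $\E_*$ with weights in $[0,1)$, for which the given metric is adapted. Integrating the trace of \eqref{eq:slice} over $D_z$ and letting $z\to0$ gives $\lambda(\E)=\lambda$. By \emph{Theorem \ref{thm:main}} and \emph{Theorem \ref{thm:asym}}(3), $\E_*$ belongs to (a).

The statement on exponential decay follows from \emph{Theorem \ref{thm:asym}}(1) and (2). If $n=2$, torsion-free sheaves on $D$ are locally free. Also $|F|\leq C|\iota_\nu F|+C$ by \eqref{eq:slice}, so finite energy implies bounded curvature by \emph{Theorem \ref{thm:eps}}.
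\end{proof}

\subsection{Reflexive sheaves}\label{sub:reflexive}

The definitions of \emph{Section \ref{sec:setting}} make sense for a reflexive sheaf $\E$ on $\bar W$ which is locally free near $D$. Let $\Sigma\subset W$ be its singular set. Admissible metrics are defined in \emph{Appendix \ref{app}}.

\begin{theorem}
For such sheaves, \emph{Theorems \ref{thm:asym}} and \emph{\ref{thm:main}} hold among metrics which are admissible near $\Sigma$.
\end{theorem}

\begin{proof}
\emph{Section \ref{sec:end}} and \emph{Lemma \ref{lem:extend}} concern only the end, and are unchanged.

We first need an admissible metric near $\Sigma$. The form \eqref{eq:tilde} has finite mass, so by the Skoda-El Mir theorem it extends to a closed current on $\bar W$, bounded below by $c\bar\omega$. Its mass on a ball of radius $\varrho$ centred on $D$ is $O(\varrho^{2n-2+\delta/2})$, so its Lelong numbers vanish. Demailly's regularisation \cite{Dem} then gives smooth K\"ahler forms $\tilde\omega+i\partial\db u_k$ on $\bar W$, with $u_k\to0$ locally uniformly on $W$. Over a collar along the end, take a regularised maximum of $u_k$ and a small function which is positive on the inner side and negative on the outer side. For large $k$ this produces a K\"ahler form on $\bar W$ equal to $\omega$ near $\Sigma$. \emph{Theorem \ref{thm:BS}} now provides an admissible metric. We rescale it so that its determinant is smooth, and patch it to the end solution.

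The set $\Sigma$ has real codimension at least six. So there are cut-off functions $\zeta_\varepsilon$, vanishing near $\Sigma$, with $|\nabla^k\zeta_\varepsilon|\leq C\varepsilon^{-k}$ and $\zeta_\varepsilon=1$ outside a set of volume $O(\varepsilon^6)$. As $\Delta\zeta_\varepsilon\to0$ in $L^2$, our differential equations and inequalities for $L^2_{loc}$ functions extend across $\Sigma$. This has three consequences.
\begin{itemize}
\item The manifold $W\setminus\Sigma$ satisfies the hypotheses of \emph{Theorem \ref{thm:Moc}}.
\item The uniqueness argument applies, since any two admissible metrics are locally at bounded distance (apply \emph{Theorem \ref{thm:BS}} to the identity map).
\item Formula \eqref{eq:CW} holds across $\Sigma$. Indeed, \emph{Theorem \ref{thm:BS}} bounds $|\sigma|$ from above. Pairing $\sigma$ with a local section of the dual sheaf bounds it from below by the modulus of a nonzero holomorphic function. So $\log|\sigma|\in L^2_{loc}$.
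\end{itemize}
Subsheaves extend across $\Sigma$ by Levi's theorem, applied to their Pl\"ucker coordinates. Endomorphisms extend by reflexivity. Thus the proof of \emph{Theorem \ref{thm:main}} goes through, and gives a solution $He^\xi$ with $H$ admissible and $\xi$ bounded.

Finally, by \eqref{eq:cacc}, the integral of $\DD$ over the support of $d\zeta_\varepsilon$ is $O(\varepsilon^4)$. Let $\phi$ be a fixed cut-off equal to $1$ near $\Sigma$. \emph{Lemma \ref{lem:BC}} and \eqref{eq:Dlower} bound $\int\phi\zeta_\varepsilon\,q_{He^\xi}$ independently of $\varepsilon$. So the solution has square integrable curvature near $\Sigma$.
\end{proof}

\subsection{Examples}

In both examples $\bar W$ is the blow-up of a Fano $3$-fold $X$ along the smooth base curve of an anticanonical pencil, and $D$ is a smooth member of the pencil. We give $W$ the Calabi-Yau metric in the class of $\bar\omega$ \cite{Kov,HHN}. The bundles are pulled back from $X$, and have trivial determinant and the single weight $0$. They yield irreducible $G_2$-instantons on $W\times S^1$ with structure group $SU(2)$. In neither case is $\E|_D$ polystable.

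\paragraph{Polynomial decay.}
Let $X=(\PP^1)^3$, $L=\OO(2,1,2)$ and $M=\OO(2,-3,2)$. Take $[\bar\omega]=c_1(L)+[D]$, which is ample because $\bar W\subset X\times\PP^1$. One computes
$$M\cdot L\cdot D=0,\qquad M\cdot[\bar\omega]^2=-8,\qquad M\cdot M\cdot D=-32 .$$
So $\lambda(M)=0$, and $\deg M<0$ by \eqref{eq:topdeg}. Since $h^1(X,M^2)=125$ and $h^1(X,M^2\otimes K_X)=63$, there is an extension
$$0\to M\to\E\to M^{-1}\to0$$
which does not split over $D$. Thus $\E|_D$ is semistable and not polystable.

Let $\Sh\subset\E$ be saturated of rank one, with $\lambda(\Sh)=0$. The map $\Sh|_D\to M^{-1}|_D$ vanishes, since otherwise it would be an isomorphism and would split the extension. Hence $\Sh|_D\simeq M|_D$. If $\Sh\to M^{-1}$ were nonzero, dividing by a power of $z$ would give an isomorphism $M|_D\simeq M^{-1}|_D$. This contradicts $M\cdot M\cdot D\neq0$. So $\Sh=M$, and $\E$ is stable.

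The resulting instanton has bounded curvature, and $cs^{-b}\leq\sup_{Y_s}|N|\leq Cs^{-2}$ for large $s$.

\paragraph{Unbounded curvature.}
Let $X=\PP^3$, let $f_0,\dots,f_3,f'$ be general quartics, and use the pencil spanned by $D=\{f_0=0\}$ and $D'=\{f'=0\}$. Let $\E$ be the cohomology of the monad
$$\OO(-4)\xrightarrow{(f_1,-f_0,f_3,-f_2)}\OO^{\oplus4}\xrightarrow{(f_0,f_1,f_2,f_3)}\OO(4).$$
Over $D$, the first basis vector gives a section of $\E$ vanishing exactly on the nonempty finite set $Z=\{f_0=f_2=f_3=0\}$. So $\E|_D$ is an extension of $\mathcal I_Z$ by $\OO_D$. It is semistable, with a Jordan-H\"older filtration which does not consist of subbundles.

A line bundle on $\bar W$ with $\lambda=0$ is a power of $\OO(D)$, hence trivial on $D'$. But $H^0(\E|_{D'})=0$, because $f'$ is not a linear combination of the $f_i$. There are therefore no subsheaves to test, and $\E$ is stable.

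The resulting instanton is smooth and has finite energy, but its curvature is unbounded.

\subsection{Future developments}\label{sub:future}

The second example shows that, for $n\geq3$, finite energy does not imply bounded curvature. \emph{Theorem \ref{thm:main}} constructs such connections, but we have not proved that every finite energy connection extends across $D$. The proof of \emph{Proposition \ref{prop:iso}} needs pointwise control of the holonomy, which can fail where curvature concentrates. A complete statement should presumably allow reflexive sheaves whose singularities meet $D$. It would also be interesting to know whether the instantons with polynomial decay can be glued over twisted connected sums.

\appendix
\section{Facts from geometric analysis}\label{app}

\subsection{Existence and regularity theorems}

\begin{theorem}[Donaldson \cite{Don}]\label{thm:Dir}
Over a compact connected K\"ahler manifold with nonempty smooth boundary, every holomorphic bundle has a unique HYM metric with given constant $\lambda$ and given smooth boundary values.
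\end{theorem}

The case $\lambda\neq0$ reduces to $\lambda=0$ by a conformal change. A metric on the locally free locus of a reflexive sheaf is \emph{admissible} if $F$ is locally square integrable and $\Lambda F$ is locally bounded, across the singular set.

\begin{theorem}[Bando-Siu \cite{BS}]\label{thm:BS}
For an admissible metric, local holomorphic sections have locally bounded norm. An admissible HYM metric is smooth wherever the sheaf is locally free. Over a compact K\"ahler manifold, every reflexive sheaf has an admissible metric, and every stable one has an admissible HYM metric.
\end{theorem}

\begin{theorem}[Uhlenbeck-Yau \cite{UY}]\label{thm:UY}
Let $\pi$ be a $W^{1,2}_{loc}$ endomorphism of a Hermitian holomorphic bundle, with $\pi=\pi^*=\pi^2$ and $(1-\pi)\db\pi=0$. Then $\pi$ is almost everywhere the projection onto a coherent subsheaf.
\end{theorem}

\begin{theorem}[Mochizuki {\cite[\S2]{Moc2}}]\label{thm:Moc}
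Let $X$ be a connected K\"ahler manifold on which bounded subharmonic functions are harmonic. Suppose there is a positive integrable function $\varphi$ such that every bounded $u\geq0$ with $\Delta u\leq B\varphi$ satisfies $\sup u\leq C_B(1+\int u\varphi)$. Let $H$ be a metric on a holomorphic bundle with $|\Lambda F_H|=O(\varphi)$ and $\tr\Lambda F_H=0$. Assume that
$$\int_X\big(\tr(\pi\,i\Lambda F_H)-|\db\pi|^2\big)<0$$
for every proper nonzero saturated subsheaf. Then there is a metric $H'$ with $\Lambda F_{H'}=0$ and $d(H,H')$ bounded.
\end{theorem}

\begin{theorem}[Mochizuki {\cite[Theorems 21.3.1 and 21.3.2]{Moc1}}; see also \cite{FFO}]\label{thm:acc}
Let a Hermitian holomorphic bundle over $W$ have curvature bounded, near $D$, with respect to $s^{-2}(ds^2+d\alpha^2)+|dx|^2$. Then the holomorphic sections of norm $O(|z|^{-\varepsilon})$, for all $\varepsilon>0$, form a locally free extension over $\bar W$. Their orders of growth define a parabolic structure with weights in $[0,1)$. The metric is at distance $O(\log s)$ from a model metric for this structure.
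\end{theorem}

\begin{theorem}[Uhlenbeck, Nakajima \cite{Nak}]\label{thm:eps}
On a manifold of bounded geometry and real dimension $2n$, there are $\varepsilon_0,\varrho_0>0$ with the following property. A Yang-Mills connection on a ball of radius $\varrho\leq\varrho_0$, with $\varrho^{4-2n}\int|F|^2\leq\varepsilon_0$, satisfies $|F|\leq C\varrho^{-2}$ at the centre.
\end{theorem}

\begin{theorem}[{\cite[Proposition 2.7]{HHN}}, {\cite[\S2.2]{JW}}]\label{thm:poisson}
If $f$ is a smooth function on $W$ which decays exponentially with all derivatives, then $f=\Delta(u+c_1s)$ for a bounded smooth $u$ and a constant $c_1$. Moreover $c_1=0$ if $\int f=0$.
\end{theorem}

\subsection{A polynomial interior estimate}

Interior estimates for HYM metrics are well known \cite{BS,JW}. We need their constants to be polynomial.

\begin{lemma}\label{lem:interior}
Let $h$ be a HYM metric on the trivial holomorphic bundle over a coordinate ball of radius $\varrho\leq1$, on which the K\"ahler metric and its inverse are bounded with all derivatives. If $\kappa^{-1}\leq h\leq\kappa$, then at the centre $|\nabla^kh|\leq C_k(\kappa/\varrho)^{b_k}$, where $C_k$ and $b_k$ are independent of $h$, $\kappa$ and $\varrho$.
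\end{lemma}

\begin{proof}
Let $\tau=h^{-1}\partial h$, so that $\db\tau=F_h$. Since $\Lambda F_h$ is a constant scalar, the Bianchi identity shows that $\nabla^*\nabla\tau$ is a contraction of $\tau$ with the Ricci tensor. Hence $\Delta|\tau|_h^2\leq C|\tau|_h^2$.

The equation also reads
$$\Delta h=\lambda h+i\Lambda(\db h\,h^{-1}\wedge\partial h),$$
whose trace gives $\Delta\tr h\leq C\kappa-\kappa^{-1}|\tau|^2_h$. Testing against a cut-off, we find that the mean of $|\tau|_h^2$ on the half ball is at most $C\kappa^2\varrho^{-2}$. By the mean value inequality, $|\tau|_h\leq C\kappa/\varrho$ on a smaller ball. The right-hand side of the displayed equation is now polynomially bounded. Linear $L^p$ and Schauder estimates on shrinking balls give the result.
\end{proof}

\end{document}
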